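\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title[A LG mirror theorem for all states]{A Landau--Ginzburg mirror theorem \\ for all states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\aA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\st}{\mathbf{H}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\grj}{\mathfrak{j}}
\newcommand{\bB}{\mathfrak{B}}
\newcommand{\og}{{\overline{\gamma}}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\cvir}{c_{\mathrm{vir}}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\tp}{\mathrm{top}}
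\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\MF}{MF}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\begin{document}

\begin{abstract}
We compute Polishchuk and Vaintrob's virtual class in genus zero for every non-degenerate quasi-homogeneous polynomial, every admissible group of diagonal symmetries, and arbitrary insertions, narrow or broad.
Each correlator is an explicit finite sum over trees, whose terms are hypergeometric factors times periods of algebraic cycles swept out by linear spaces.
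This yields a mirror theorem on the entire state space.
For homogeneous polynomials in at least five variables with central charge greater than two, and the minimal group, we obtain a closed hypergeometric formula containing all the broad states.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
Quantum singularity theory, or FJRW theory, assigns to a Landau--Ginzburg (LG) orbifold $(W,G)$ a state space $\st$ and virtual classes $\cvir\colon\st^{\otimes n}\to H^*(\Mb_{g,n})$.
Fan, Jarvis, and Ruan constructed it analytically \cite{FJR}, and Polishchuk and Vaintrob gave an algebraic construction \cite{PV2}.
When the spin line bundles never have sections, the virtual class is a top Chern class.
This property is called concavity. Already in genus zero it can fail for two separate reasons: a weight of $W$ may not divide the degree, or several insertions may be broad.

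Gu\'er\'e \cite[Theorem 3.21]{Gu} computed the genus-zero class beyond concavity under three hypotheses. The polynomial is invertible, the insertions are invariant under the maximal group of diagonal symmetries, and each Fermat, chain, or loop summand contains a concave variable.
He deduced a mirror theorem for chain polynomials, and pointed out that his method does not reach the other broad states.
We remove all three hypotheses.

\subsection{Concavity and broad states}
Mirror theorems for the narrow states of Fermat polynomials are proved in \cite{CR,CIR,RR}, and wall-crossing in all genera in \cite{Zh}.
Gu\'er\'e extended his formula to Hodge integrals and to an equivariant setting \cite{Gu2,Gu3}, again for invariant states.
For invertible polynomials with maximal group, mirror symmetry is proved in \cite{HLSW,HPSV} by reconstruction from a few correlators.
Shoemaker \cite{Sh} obtained I-functions for a large class of gauged linear sigma models, and Shen and Zhang \cite{SZ} conjectured a mirror formula along a line of narrow states.

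The other broad states have been treated in particular families, mostly by means of the WDVV equations, see for instance \cite{FJR,BP,Orb}.
Yet they often make up most of the state space: the Fermat quintic with the group $\mu_5$ has $4$ narrow states and $204$ broad ones.

\subsection{A sum over trees}
Let $\eta$ be the pairing of $\st$.
In Definition \ref{defI} we introduce multilinear maps $I_n\colon\st^{\otimes n}\to\st[z,z^{-1}]$ by a finite formula
\begin{equation*}
\eta\bigl(I_n(\phi_1,\dotsc,\phi_n),\phi_0\bigr)=\sum_\sigma\frac{\kappa_\sigma}{z^{\dim\sigma}}\,\prod_{j=1}^N\Pi\bigl(\nu_j+h_j(\sigma)\bigr)\int_{Z_\sigma}\phi_1\otimes\dotsb\otimes\phi_n\otimes\phi_0 .
\end{equation*}
Here $\sigma$ runs over certain cones of metric trees, $\kappa_\sigma$ is a rational number, $\Pi$ is a Pochhammer symbol, and $Z_\sigma$ is a cycle swept out by an explicit family of linear spaces.
These data depend only on the weights and on the sectors of the insertions. The polynomial $W$ enters only through the period $\int_{Z_\sigma}$, which is a Grothendieck residue.

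For a rooted tree $T$ with leaves $1,\dotsc,n$ and $|T|$ vertices, each with at least two inputs, let $I_T$ be the composition of the maps $I_k$ along $T$, where only the non-negative powers of $z$ are kept at the output of each vertex other than the root.
We write $[\,\cdot\,]_-$ for the part with negative powers of $z$.

\begin{thm}[See Theorem \ref{main}]
For every LG orbifold $(W,G)$, every $n\geq2$, and all states $\phi_0,\dotsc,\phi_n$, Polishchuk and Vaintrob's class satisfies
\begin{equation*}
\int_{\Mb_{0,n+1}}\frac{\cvir(\phi_1,\dotsc,\phi_n,\phi_0)}{z-\psi_0}=\sum_T(-1)^{|T|-1}\,\eta\bigl([I_T(\phi_1,\dotsc,\phi_n)]_-,\phi_0\bigr).
\end{equation*}
Contracting these numbers along edges gives the integral of $\cvir$ over each boundary stratum, and hence the class itself.
\end{thm}

\subsection{Mirror symmetry}
The maps $I_n$ are the Taylor coefficients of a big I-function defined on all of $\st$.

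\begin{thm}[See Theorem \ref{main}]
For every LG orbifold, we have $I(\phi,z)=J(\bt(\phi,z),z)$, where $\bt$ is a formal change of variables of $\st$ whose coefficients are polynomials in $z$.
\end{thm}

One may hope to do without the cycles and to use only the pairing of the broad states.
Example \ref{binary} shows that this is impossible in general.
It is possible for most homogeneous polynomials.

\begin{thm}[See Theorem \ref{closed}]
Let $W$ be homogeneous of degree $d$ in $N\geq5$ variables, with $N(1-2/d)>2$, and let $G=\mu_d$.
Write a state as $\sum_{i=1}^{d-1}t_ie_i+\phi$, with $\phi$ broad. Then the two theorems above also hold for
\begin{equation*}
I^\circ=e^{t_1/z}\biggl(\phi+z\sum_{k_2,\dotsc,k_{d-1},m\geq0}\ \prod_{i=2}^{d-1}\frac{t_i^{k_i}}{k_i!\,z^{k_i}}\cdot\frac{\eta(\phi,\phi)^m}{m!\,(2dz)^m}\,\Pi(\mu)\,\Pi(\mu+m)^{N-1}e_{d\mu}\biggr),
\end{equation*}
where $d\mu=1-2m+\sum_i(i-1)k_i$.
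\end{thm}

In Gromov--Witten theory, Hu \cite{Hu} used monodromy to reduce the dependence on primitive classes to their pairing. Our proof does not use monodromy.

\begin{rem}
All our results are in genus zero.
They concern Polishchuk and Vaintrob's class, and we prove nothing new about its comparison with the analytic class of \cite{FJR}.
They apply to the latter wherever the comparison is known, for instance on narrow states \cite{CLL} and in the cases of \cite[Sect.~3.6]{Gu}.
\end{rem}

\subsection{Colliding broad points}
As in \cite{CFK,RR}, we let marked points collide and use Givental's localization on graph spaces \cite{Gi}.
The difficulty is that the evaluation map at a broad point acquires poles at collisions, so that a broad state cannot be pulled back.
We pull it back to the closure of the graph of the evaluation maps instead.
This operation is local on the curve, which is all that the mirror theorem requires.
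Moreover, the closure is resolved by blowing up monomial ideals, and this makes the result explicit.

\subsection{Structure of the paper}
Sect.~\ref{s1} introduces state spaces, periods, and spin curves with colliding markings.
Sect.~\ref{s2} defines a topological virtual class for such curves, and shows that formulas proved for it also hold for Polishchuk and Vaintrob's class.
Sect.~\ref{s3} defines the maps $I_n$ and identifies them with equivariant integrals.
Sect.~\ref{s4} proves the three theorems and gives examples.

\section{Quantum singularity theory}\label{s1}
We use two versions of the state space, an algebraic one and a topological one.
We never identify them. They are linked by algebraic cycles, which have periods in both.

\subsection{Conventions and notations}
Cohomology has complex coefficients, $H^*_K(X)$ stands for $H^*(X,X\setminus K)$, and $H_*$ is Borel--Moore homology.
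We write $\td$ for the Riemann--Roch transformation of \cite{BFM}.
State spaces are $\ZZ/2$-graded, all maps between them are even, and the Koszul sign rule is understood.
We put $[n]=\{1,\dotsc,n\}$. For a Laurent polynomial in $z$, we write $f=[f]_++[f]_-$, where $[f]_+$ is the polynomial part.

\subsection{State space and periods}\label{state}
An LG orbifold consists of a quasi-homogeneous polynomial $W$ on $\CC^N$, with charges $0<q_j\leq 1/2$ and an isolated critical point, and of a finite group $G$ of diagonal symmetries of $W$ containing $\grj=\exp(2\pi\ci q)$.
We write $\gamma\in G$ as $\exp(2\pi\ci\Gamma)$ with $\Gamma\in[0,1)^N$, and denote its fixed subspace by $V^\gamma$.
The two state spaces are the direct sums over $\gamma\in G$ of
\begin{equation*}
\st^\PV_\gamma=HH_*(\MF(V^\gamma,W))^G\qquad\text{and}\qquad\st_\gamma^\tp=H^*_{\{\re W\geq0\}}(V^\gamma)^G .
\end{equation*}
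The first is the invariant part of the Jacobian ring times the volume form \cite{PV1}. The second is concentrated in degree $\dim V^\gamma$.
If $V^\gamma=0$, the sector is narrow and both spaces are spanned by $e_\gamma=1$.
We omit the superscript in statements about both versions.

For a tuple $\og$, let $\aA^\og=\prod_iV^{\gamma(i)}$, with coordinates $y_j(i)$. Let $W_\og=\sum_iW(y(i))$, and let $Y_\og\subset\aA^\og$ be its zero locus.
By the Thom--Sebastiani theorem, $\bigotimes_i\st_{\gamma(i)}$ is the $\prod_iG$-invariant part of the corresponding space for $W_\og$.

A coherent sheaf $\cG$ on $Y_\og$ has a class $\cl(\cG)\in\bigotimes_i\st_{\gamma(i)}$.
In the algebraic version we take the Chern character of the matrix factorization $\cG^{\mathrm{st}}$ which stabilizes $\cG$.
In the topological version we take the image of $\td(\cG)\in H_*(Y_\og)=H^*_{Y_\og}(\aA^\og)$.
In both cases we then average over $\prod_iG$.

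Topological states can be given smaller supports. Let $\|y\|$ be the function on $V^\gamma$ equal to $1$ on the unit sphere and homogeneous of degree one for the weights $q_j$.
Since $0$ is a regular value of $\re W$ on the sphere, for small $\epsilon>0$ every state lifts uniquely to a class supported on
\begin{equation}\label{strict}
\Omega_\gamma=\{\re W(y)\geq\epsilon\|y\|\}.
\end{equation}

\begin{dfn}
Let $Z\subset Y_\og$ be a quasi-homogeneous subvariety of dimension $\frac12\dim\aA^\og$. Its \emph{period} is a linear form $\int_Z$ on $\bigotimes_i\st_{\gamma(i)}$.
In the topological version it is the cap product with $[Z]$, which is defined because $\prod_i\Omega_{\gamma(i)}$ meets $Y_\og$ only at the origin.
In the algebraic version it is the map induced on Hochschild homology by the functor $M\mapsto M\otimes\cO_Z$, with values in two-periodic complexes with finite-dimensional cohomology.
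We extend periods linearly to cycles, and set $\int_Z=0$ in other dimensions.
\end{dfn}

The algebraic period is the residue pairing with $\Ch(\cO_Z^{\mathrm{st}})$. It can be computed from a free resolution of $\cO_Z$ by the supertrace formula \cite[Theorem 3.2.3]{PV1}.
Classes and periods are multiplicative under external products.

Let $\zeta=\exp(\pi\ci q)$, so that $W(\zeta y)=-W(y)$, and let $\Delta_\gamma\subset Y_{(\gamma,\gamma^{-1})}$ be the graph of $\zeta$. The pairing and the copairing are
\begin{equation*}
\eta=\sum_\gamma\int_{\Delta_\gamma},\qquad\delta=\sum_\gamma\cl(\cO_{\Delta_\gamma})=\sum_a\varphi_a\otimes\varphi^a .
\end{equation*}

\begin{lem}\label{inverse}
The form $\eta$ is graded symmetric, and $\sum_a\eta(\phi,\varphi_a)\varphi^a=\phi$.
\end{lem}

\begin{proof}
The element $\zeta^2=\grj$ acts trivially on states. The transpose of $\Delta_\gamma$ is a translate of $\Delta_\gamma$ by $\grj$, which gives the symmetry.
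The composite of the correspondence $\Delta_\gamma$ with itself is the graph of $\grj$. By functoriality of Hochschild homology, this gives the second claim in the algebraic version.
In the topological version, push forward $\phi(y)\cup[\Delta_\gamma](\zeta y,y')$ along $y$.
The support lies in $\{\epsilon\|y\|\leq\re W(y)\leq\re W(y')\}$, which is proper over $y'$.
A direct computation gives $\phi$, and the Thom--Sebastiani decomposition of $[\Delta_\gamma]$ gives $\sum_a\eta(\phi,\varphi_a)\varphi^a$.
\end{proof}

\subsection{Spin curves with colliding markings}\label{curves}
For a marking of type $\gamma(i)$, we put $a(i)=\Gamma(i)-q\in\QQ^N$.

\begin{dfn}
Let $S$ be a smooth Deligne--Mumford stack with quasi-projective coarse space.
A \emph{family} over $S$ consists of a genus-zero twisted curve $\pi\colon C\to S$, with orbifold structure only at the nodes, of sections $p_i$ of its smooth locus, of line bundles $L_1,\dotsc,L_N$, and of isomorphisms
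\begin{equation*}
\textstyle\bigotimes_jL_j^{m_j}\simeq\omega_\pi^{\langle m,q\rangle}\bigl(-\sum_i\langle m,a(i)\rangle\,p_i\bigr),
\end{equation*}
multiplicative in $m$, for all $G$-invariant Laurent monomials $x^m$.
The sections may meet, but only transversally: the positions of colliding markings relative to one of them are part of a system of local coordinates on $S$.
\end{dfn}

For stable curves, these are the usual spin structures with the orbifold structure at the markings forgotten.
A genus-zero curve with $n$ markings satisfying $\prod_i\gamma(i)=\grj^{n-2}$, and with stabilizers of order $|G|$ at the nodes, has exactly one spin structure up to isomorphism \cite{Ch2,FJR}.
Each space of marked curves used below therefore carries a family after passing to a stack with the same coarse space, and we identify the two cohomology rings.

Put $E=\bigoplus_jL_j$, $D=\sum_ip_i$, and $E_D=\pi_*(E|_D)$.
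A monomial $x^m$ of $W$ has $\langle m,q\rangle=1$ and $\langle m,a(i)\rangle\geq-1$.
Hence a local section $x$ of $E$ gives sections $W(x)$ of $\omega_\pi(D)$ and $dW(x)$ of $E^\vee\otimes\omega_\pi(D)$.
The sum of the residues of $W(x)$ along $D$ is a function
\begin{equation*}
w\colon E_D\to\CC,
\end{equation*}
whose differential along the fibers is the polar part of $dW(x)$.

Let $u$ be a local coordinate near a cluster of markings. Extracting roots of units, we find frames of the $L_j$, unique up to $G$, in which the isomorphisms above are given by $\prod_i(u-p_i)^{\langle m,a(i)\rangle}du^{\langle m,q\rangle}$.
Let $P_j(u)$ be the components of $x$ in these frames. Where the markings are distinct, the evaluation of $x$ at $p_i$ is the point $y(i)\in V^{\gamma(i)}/G$ with coordinates
\begin{equation}\label{eval}
y_j(i)=P_j(p_i)\prod_{k\neq i}(p_i-p_k)^{a_j(k)}\qquad\text{for }\Gamma_j(i)=0 .
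\end{equation}
The same branch of each logarithm is used for all $j$. We have $w=\sum_iW(y(i))$.

\section{Virtual class from Thom classes}\label{s2}
In Sect.~\ref{collide} we extend products of states across collisions, and in Sect.~\ref{thom} we define the class of a family. States are topological in these two parts.
The definition is a finite-dimensional form of Witten's equation, close to those of \cite{CLL,KL}.
In Sect.~\ref{compare} we return to matrix factorizations.

\subsection{Insertions at colliding points}\label{collide}
Given a family, let
\begin{equation*}
\textstyle\cZ\subset E_D\times\prod_iV^{\gamma(i)}/G
\end{equation*}
be the closure of the graph of \eqref{eval}.
Let $\phi=\bigotimes_i\phi_i$ be a product of states, with the supports \eqref{strict}.
The identity $w=\sum_iW(y(i))$ holds on $\cZ$, so that $\epsilon\sum_i\|y(i)\|\leq\re w$ on the support of $\phi$.
This support is therefore proper over $E_D$. Pushing forward $\phi\cap[\cZ]$ and applying Poincar\'e duality, we obtain
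\begin{equation*}
\widetilde\phi\in H^*_{\{\re w\geq0\}}(E_D).
\end{equation*}
When the markings are distinct, this is the usual pull-back of $\phi$.

\begin{lem}\label{local}
The class $\widetilde\phi$ commutes with base change between families.
If the markings form two groups which never meet, it is the product of the classes of the two groups.
Adding a marking with the state $e_\grj$ replaces it by its pull-back.
\end{lem}

\begin{proof}
By \eqref{eval} and transversality, $\cZ$ is locally the inverse image, under a submersion, of a product of standard models, one for each cluster of markings.
Closures and fundamental classes commute with such inverse images and with products. This proves the first two claims.
A marking of type $\grj$ is narrow and has $a=0$, so it does not appear in \eqref{eval}.
\end{proof}

\subsection{The class of a family}\label{thom}
We normalize Serre duality so that the class in $H^1(\omega)$ of a polar part has trace equal to minus its residue.

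\begin{dfn}
A \emph{presentation} consists of a quasi-isomorphism $R\pi_*E\simeq[\beta\colon A\to B]$, with $A$ and $B$ vector bundles, and of a surjection $\ev\colon A\to E_D$ representing restriction to $D$. We write $w$ for $w\circ\ev$.
A \emph{cosection} is a continuous map $\alpha\colon A\to B^\vee$ over $S$, not linear in general, such that
\begin{enumerate}
\item[(C1)] $\langle\alpha(x),\beta(x)\rangle=w(x)$;
\item[(C2)] if $x\in\ker\beta=H^0(E)$ and $dW(x)$ has no pole, then $\alpha(x)$ is the element $dW(x)$ of $H^0(E^\vee\otimes\omega)=(\operatorname{coker}\beta)^\vee$.
\end{enumerate}
\end{dfn}

Presentations exist because $S$ has the resolution property \cite{Kr}; one makes $\ev$ surjective by adding the acyclic complex $[E_D\to E_D]$.
Taking difference quotients in (C1) gives
\begin{equation}\label{dw}
\alpha(x)\circ\beta=d_xw\qquad\text{for }x\in\ker\beta.
\end{equation}
It follows that $\alpha$ and $\beta$ vanish simultaneously only on the zero section. Indeed, at such a point $dW(x)$ has no pole by \eqref{dw}, it vanishes by (C2), and $W$ has an isolated critical point.

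\begin{lem}
The cosections of a presentation form a non-empty convex set.
\end{lem}

\begin{proof}
Convexity is clear. By partitions of unity, it suffices to prove existence locally on $S$.
Choose a sufficiently ample divisor $R\subset C$ disjoint from the nodes and the markings, and take $A=\pi_*E(R)$ and $B=\pi_*(E(R)|_R)$.
Near $R$, write $x=x_++x_-$, where $x_-=\beta(x)$ is the polar part. The residue theorem gives
\begin{equation*}
w(x)=-\Res_R\bigl(W(x)-W(x_+)\bigr)=-\Res_R\Bigl\langle\int_0^1dW(x_++sx_-)\,ds,\ x_-\Bigr\rangle,
\end{equation*}
and the integral defines a cosection $\alpha$.
Any other presentation $(\beta_1,\ev_1)$ has locally a chain map $f$ to this one, inducing the identity of $R\pi_*E$, with $\ev\circ f=\ev_1+h\beta_1$ for some $h$. Then
\begin{equation*}
\alpha_1(x)=f^\vee\alpha(fx)-h^\vee\int_0^1dw(\ev_1x+sh\beta_1x)\,ds
\end{equation*}
is a cosection for it.
\end{proof}

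A Hermitian metric on $B$ turns $\alpha$ into a map $\overline\alpha\colon A\to B$. At a zero of $\beta+\overline\alpha$ we have $w=-|\alpha|^2$.
Hence the zero locus of $\beta+\overline\alpha$ meets $\{\re w\geq0\}$ exactly in the zero section.
With $\Th$ the Thom class of $B$, we can thus integrate along the fibers of $A$ and set
\begin{equation}\label{defc}
c(\phi)=\int_{A/S}(\beta+\overline\alpha)^*\Th\cup\ev^*\widetilde\phi\ \in H^*(S).
\end{equation}
For $S=\Mb_{0,n}$ we denote this class by $\cvir^\tp$. In the narrow and concave case it is $c_{\mathrm{top}}(R^1\pi_*E)$.

\begin{lem}
The class \eqref{defc} is independent of all choices and commutes with base change between families.
\end{lem}

\begin{proof}
By convexity, it depends neither on the metric nor on the cosection.
For a fixed presentation, it commutes with base change by Lemma \ref{local}. In particular it is constant when the presentation varies over $S\times\aA^1$.

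Adding an acyclic complex $[F\to F]$, with any map $F\to E_D$, does not change the class: we deform that map to zero, pull back $\alpha$, and integrate the Thom class of $F$.
To compare two presentations, we may assume that the coarse space of $S$ is affine, by Jouanolou's trick.
Vector bundles are then projective, so the two complexes become isomorphic after adding acyclic ones.
The two maps $\ev$ differ by some $h\beta$. After adding $[E_D\to E_D]$ once more, the line joining them consists of surjections.
\end{proof}

If $\CC^*$ acts on a family, we apply \eqref{defc} to the finite-dimensional approximations of the Borel construction and obtain an equivariant class.
It can be computed from an equivariant presentation, with metric and cosection averaged over the circle.

\begin{lem}\label{split}
If a family is the union of two families $C'$ and $C''$ glued at a node, then $c_C(\phi'\otimes\phi'')=\sum_ac_{C'}(\phi'\otimes\varphi_a)\,c_{C''}(\varphi^a\otimes\phi'')$.
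\end{lem}

\begin{proof}
The branches of the node have types $\gamma$ and $\gamma^{-1}$. After a finite \'etale base change, the evaluations $y',y''$ at the branches take values in $V^\gamma$, and two sections glue exactly when $(y',y'')\in\Delta_\gamma$.
Choose $G$-equivariant presentations and cosections for $C'$ and $C''$.
The inverse image $A\subset A'\oplus A''$ of $\Delta_\gamma$, with $B=B'\oplus B''$, is a presentation for $C$.

The map $\alpha'+\alpha''$ satisfies (C1) on $A$, and satisfies (C2) when $y'=0$.
Suppose that $x$ is as in (C2) and $y'\neq0$. By \eqref{dw} and the residue theorem, the forms $(\alpha'+\alpha'')(x)$ and $dW(x)$ on $H^1(C,E)$ pull back, under $V^\gamma\to H^1(C,E)$, to the same non-zero form $\pm dW(y')$.
Hence no map in the segment joining $\alpha'+\alpha''$ to a cosection vanishes on $\ker\beta\setminus0$, and we may compute $c_C$ with $\alpha'+\alpha''$.

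Thus $c_C$ is the fiber integral over $A'\oplus A''$ of the product of the two Thom classes, of $\widetilde\phi'\cup\widetilde\phi''$, and of the pull-back of $[\Delta_\gamma]$.
It depends only on the image of $[\Delta_\gamma]$ in cohomology with support in $\{\re(W(y')+W(y''))\geq0\}$.
The group $G\times G$ acts on the fibers and preserves the other factors, so we may replace this image by its average, which is the component of $\delta$ indexed by $\gamma$.
\end{proof}

\subsection{Comparison with Polishchuk and Vaintrob's class}\label{compare}
We recall from \cite[Sect.~4.2 and 5.1]{PV2} what we need, with the normalization of \cite[Sect.~2]{Gu}.
Let $S$ be a smooth projective variety mapping onto the moduli space of stable rigidified spin curves of type $\og$.
Over $S$ there are a resolution $[\beta\colon A\to B]$ of $R\pi_*E$, a surjection $\ev\colon A\to\aA^\og$ representing the evaluation, and a quasi-homogeneous polynomial map $\alpha$ satisfying (C1) and (C2).
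As the markings are distinct, $w$ and $\widetilde\phi$ are pulled back from $\aA^\og$, so these data compute \eqref{defc}.
The Koszul matrix factorization $\{-\alpha,\beta\}$ on the total space $p\colon A\to S$ gives a functor and a class
\begin{equation*}
\Phi(M)=p_*\bigl(\ev^*M\otimes\{-\alpha,\beta\}\bigr),\qquad\cvir^\PV=\frac{\Td(B)}{\Td(A)}\,\Phi_*,
\end{equation*}
where $\Phi_*$ is the induced map from Hochschild homology to $H^*(S)$. It satisfies $\Phi_*\Ch(M)=\Ch\Phi(M)$. We regard $\cvir^\PV$ as a class on $\Mb_{0,n}$.

The next lemma is a variant of the comparisons in \cite{Ch1,CLL}; its proof uses the blow-up of \cite{KL}.

\begin{lem}\label{RR}
Let $B$ be a vector bundle on a quasi-projective scheme $X$, and let $\beta$ and $\alpha$ be algebraic sections of $B$ and $B^\vee$ with $\langle\alpha,\beta\rangle=0$.
For a coherent sheaf $\cG$, let $H^\pm$ be the cohomology sheaves of $\cG\otimes\{-\alpha,\beta\}$. Then, in the homology of $\{\alpha=\beta=0\}$,
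\begin{equation*}
\td(H^+)-\td(H^-)=\Td(B)^{-1}\,(\beta+\overline\alpha)^*\Th\cap\td(\cG).
\end{equation*}
\end{lem}

\begin{proof}
Both sides are additive in $\cG$ and commute with proper push-forward.
We may therefore assume that $X$ is smooth, that $\cG=\cO_X$, and that either $\alpha=0$ or the zero scheme of $\alpha$ is a Cartier divisor $R$.
The first case is the Riemann--Roch formula with supports for a Koszul complex \cite{BFM}.
In the second case, $\beta$ is a section of the kernel $B'$ of the surjection $B\to\cO(-R)$. Deforming $B$ to $B'\oplus\cO(-R)$ changes neither side.
The complex is then the tensor product of the Koszul complex of $(B',\beta)$ with $[\cO\to\cO(R)]$. Its localized Chern character is $\Td(B')^{-1}\beta^*\Th_{B'}\cdot(1-e^R)$.
Finally, $1-e^R=-\Td(\cO(-R))^{-1}[R]$, and $\overline\alpha^*\Th_{\cO(-R)}=-[R]$.
\end{proof}

\begin{lem}\label{numerical}
For a coherent sheaf $\cG$ on $Y_\og$, the class $\cvir(\cl\cG)$ and the periods $\int_Z\cl\cG$ are the same in the two versions.
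\end{lem}

\begin{proof}
Replacing $\cG$ by the sum of its translates, we can ignore the averaging.
The complex $\Phi(\cG^{\mathrm{st}})$ has the same cohomology as $\ev^*\cG\otimes\{-\alpha,\beta\}$, and $\td(\ev^*\cG)=\Td(S)\Td(A)\ev^*\td(\cG)$.
The first claim follows from Lemma \ref{RR} applied to $\ev^{-1}(Y_\og)$.

For the second, put $\beta=y-y'$ on $\aA^\og\times Z$, and choose $\alpha$ with $\langle\alpha,\beta\rangle=W_\og(y)-W_\og(y')=W_\og(y)$.
The factorization $\{-\alpha,\beta\}$ resolves the diagonal copy of $Z$. Hence the algebraic period is the Euler characteristic of $(\cG\boxtimes\cO_Z)\otimes\{-\alpha,\beta\}$.
By Lemma \ref{RR}, it is the integral of $(\beta+\overline\alpha)^*\Th\cup\cl^\tp(\cG)$ over $[\aA^\og]\times\td(\cO_Z)$.
Give $\cl^\tp(\cG)$ the support $\prod_i\Omega_{\gamma(i)}$. For $0\leq\lambda\leq1$, the only zero of $\beta+\lambda\overline\alpha$ in this support is the origin, so we may take $\lambda=0$.
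For degree reasons only the leading term $[Z]$ of $\td(\cO_Z)$ contributes, and we get the topological period.
\end{proof}

By a \emph{cycle expression} we mean a rational linear combination of forms
\begin{equation*}
\textstyle\phi\mapsto\int_Z\phi\otimes\delta\otimes\dotsb\otimes\delta\qquad\text{on }\bigotimes_i\st_{\gamma(i)}.
\end{equation*}
It has a meaning in both versions. Products of cycle expressions, and their contractions by $\delta$, are again cycle expressions.

\begin{pro}\label{transfer}
Let $\xi\in H^*(\Mb_{0,n},\QQ)$. If the form $\int\xi\cup\cvir^\tp$ is given by a cycle expression, then $\int\xi\cup\cvir^\PV$ is given by the same expression.
\end{pro}

\begin{proof}
Let $\Theta$ be the difference between $\int\xi\cup\cvir^\PV$ and the algebraic version of the expression.
Every matrix factorization of $W_\og$ stabilizes a coherent sheaf, and $\cl(\cG)\otimes\delta\otimes\dotsb\otimes\delta$ is a sum of classes of coherent sheaves. By Lemma \ref{numerical}, $\Theta$ vanishes on all averaged Chern characters. This settles the case $\aA^\og=0$.

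We claim that $\Theta$ is the pairing with $\Ch(\theta)$ for some $\theta\in K_0(\MF(-W_\og))_\QQ$.
The class $\xi$ is algebraic \cite{Ke}. By the Riemann--Roch theorem for Hochschild homology \cite{Ra}, the form $\int\xi\cup\cvir^\PV$ is therefore a rational combination of the maps induced by functors $R\Gamma(S,F\otimes\Phi(\cdot))$, with $F$ a vector bundle.
The terms of the cycle expression are induced by the functors $M\mapsto(M\boxtimes\cO_\Delta^{\mathrm{st}}\boxtimes\dotsb\boxtimes\cO_\Delta^{\mathrm{st}})\otimes\cO_Z^{\mathrm{st}}$.
Each of these functors is the tensor product with a free factorization of $-W_\og$ which is graded, bounded below in degree, and whose fiber at the origin has finite-dimensional cohomology.
By the graded Nakayama lemma, such a factorization is homotopy equivalent to one of finite rank. Averaging over $\prod_iG$ proves the claim.

Thus $\theta$ lies in the kernel of the Euler pairing.
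For an isolated hypersurface singularity over $\CC$, Brown and Walker \cite{BW} proved that such a class has zero Chern character in periodic cyclic homology.
Hochschild homology is concentrated in one parity, so the Hodge-to-de Rham spectral sequence degenerates and $\Ch(\theta)=0$ as well.
\end{proof}

\section{Trees and cycles}\label{s3}
We define the maps $I_n$ in Sect.~\ref{defs}. In Sect.~\ref{evalsec} we prove that they compute the class of $n$ colliding points on the affine line.

\subsection{Definition of the maps $I_n$}\label{defs}
Fix $\gamma(1),\dotsc,\gamma(n)$ with $n\geq2$. For $v\subset[n]$, put
\begin{equation*}
\nu(v)=q+\sum_{i\in v}a(i),\qquad\nu=\nu([n]),\qquad\gamma(0)=\exp(-2\pi\ci\nu).
\end{equation*}
Let $\og=(\gamma(1),\dotsc,\gamma(n),\gamma(0))$ and $\bB_j=\{i\in[n]\mid\Gamma_j(i)=0\}$.
Define $\Pi\colon\QQ\to\QQ[z,z^{-1}]$ by
\begin{equation*}
\Pi(x)=1\quad\text{for }0\leq x\leq1,\qquad\Pi(x+1)=-xz\,\Pi(x)\quad\text{for }x\neq0.
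\end{equation*}

\medskip\noindent\textit{The fan.}
A \emph{tree} is a collection $T$ of subsets of $[n]$ with at least two elements, pairwise nested or disjoint, such that $[n]\in T$. Its elements are the vertices, and $[n]$ is the root.
The inputs of a vertex are the maximal vertices and singletons strictly contained in it.
The cones $\RR_{\geq0}^T$, with coordinates $\ell_v$ and lattices $\ZZ^T$, form a fan, where $\ell_v=0$ for $v\notin T$. On this fan we have the linear functions
\begin{equation*}
o_{ik}=\sum_{v\ni i,k}\ell_v\quad(i\neq k),\qquad f_{j,K}=\sum_v\ell_v\left(|K\cap v|\,\nu_j(v)+\binom{|K\cap v|}{2}\right)\quad(K\subset\bB_j).
\end{equation*}
Let $\Sigma$ be the coarsest subdivision on whose cones the $N$ functions $\min_Kf_{j,K}$ are linear.
For $\sigma\in\Sigma$, let $h_j(\sigma)$ be the smallest cardinality of a set $K$ achieving the $j$-th minimum on $\sigma$.

\medskip\noindent\textit{The weights.}
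Let $\one$ be the vector with $\ell_{[n]}=1$ and all other coordinates zero. A cone of $\Sigma$ is \emph{fixed} if its linear span contains $\one$.
The $o_{ik}$ span the dual of each $\RR^T$. For every cone $\sigma$ which is not fixed, we can thus choose a rational combination $m_\sigma$ of the $o_{ik}$ with $m_\sigma|_\sigma=0$ and $m_\sigma(\one)=1$.
For a fixed cone $\sigma$, put
\begin{equation*}
\kappa_\sigma=\sum_{0=\sigma_0\subset\dotsb\subset\sigma_k=\sigma}\ \prod_{s=1}^km_{\sigma_{s-1}}(n_{\sigma_s/\sigma_{s-1}}).
\end{equation*}
The sum runs over the chains of faces with $\dim\sigma_s=s$ in which only $\sigma_k$ is fixed. The vector $n_{\sigma_s/\sigma_{s-1}}$ is the primitive lattice generator of $\sigma_s$ modulo the span of $\sigma_{s-1}$.

\medskip\noindent\textit{The cycles.}
Let $\cP$ be the space of $N$-tuples of polynomials $P_j(u)$ of degree less than $n$.
For distinct $p_1,\dotsc,p_n\in\CC$, let $\Lambda(p)\subset\cP\times\prod_{i\geq1}V^{\gamma(i)}$ be the graph of the linear map \eqref{eval}.
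We map this product to $\aA^\og$ by setting, for $\nu_j\in\ZZ$,
\begin{equation}\label{y0}
y_j(0)=\zeta_j\cdot(\text{coefficient of }u^{-\nu_j}\text{ in }P_j).
\end{equation}

Let $\sigma$ be fixed, let $\ell$ be a lattice point in its relative interior, and let $T=\{v\mid\ell_v>0\}$.
For each $v\in T$, place the inputs of $v$ at distinct points of $\CC$, and let $b_v(i)$ be the position of the input containing $i$. Put
\begin{equation*}
p_i(t)=\sum_{v\in T,\ v\ni i}b_v(i)\,t^{\sum_{v'\supseteq v}\ell_{v'}},
\end{equation*}
and let $\Lambda^0(b)\subset\aA^\og$ be the image of the linear space $\lim_{t\to0}\Lambda(p(t))$.
The torus $(\CC^*)^T$ acts on the configurations $b$, with the factor $v'$ scaling every $b_v$ such that $v\subseteq v'$.
Let $O_\sigma$ be the space of configurations modulo a translation of each $b_v$ and modulo the subtorus spanned by $\sigma$.
We will see that $\Lambda^0(b)$ lies in $Y_\og$ and depends, up to $G^{n+1}$, only on the class of $b$ in $O_\sigma$.
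These spaces thus form a vector bundle on a finite cover of $O_\sigma$. The cycle $Z_\sigma$ is the push-forward of its total space to $Y_\og$, divided by the degree of the cover.
As usual, this push-forward is the closure of the image counted with the degree of the map, and is zero if the dimension drops.

\begin{dfn}\label{defI}
We set $I_1=\mathrm{id}$ and, for $n\geq2$ and $\phi_i\in\st_{\gamma(i)}$, we define $I_n(\phi_1,\dotsc,\phi_n)\in\st_{\gamma(0)^{-1}}[z,z^{-1}]$ by
\begin{equation*}
\eta\bigl(I_n(\phi_1,\dotsc,\phi_n),\phi_0\bigr)=\sum_{\sigma\text{ fixed}}\frac{\kappa_\sigma}{z^{\dim\sigma}}\prod_{j=1}^N\Pi\bigl(\nu_j+h_j(\sigma)\bigr)\int_{Z_\sigma}\phi_1\otimes\dotsb\otimes\phi_n\otimes\phi_0 .
\end{equation*}
\end{dfn}

\subsection{Computation of the class on the affine line}\label{evalsec}
Consider the family $\PP^1\times\aA^n\to\aA^n$ with markings $p_1,\dotsc,p_n$ and $p_0=\infty$.
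Let $\CC^*$ scale $\aA^1$, and let $z$ be the weight of its tangent line at the origin. A finite cover of $\CC^*$ acts on the spin bundles.
Equivariant integrals over non-compact spaces are defined by localization.

\begin{pro}\label{evaluation}
For $n\geq1$ and topological states, we have
\begin{equation*}
z\int_{\aA^n}c(\phi_1\otimes\dotsb\otimes\phi_n\otimes\phi_0)=\eta\bigl(I_n(\phi_1,\dotsc,\phi_n),\phi_0\bigr).
\end{equation*}
\end{pro}

In particular, $I_n$ is graded symmetric and independent of the choice of the $m_\sigma$. The same then holds in the algebraic version, by Proposition \ref{transfer} with $\xi=0$.

\begin{proof}
The left-hand side is $z^{1-n}$ times the restriction $c|_0$ of the class to the origin. Put $\phi=\phi_1\otimes\dotsb\otimes\phi_n$, and identify $E_{p_1+\dotsb+p_n}$ with $\aA^n\times\cP$.

\medskip\noindent\textit{Step 1: localization in the fibers.}
We have $\deg L_j=\lfloor-\nu_j\rfloor$. In the frame of Sect.~\ref{curves}, the section $u^l$ of $L_j$ has weight $-(l+\nu_j)z$.
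The space $H^0(L_j)$ is spanned by the $u^l$ with $0\leq l\leq-\nu_j$, and $H^1(L_j)$ by those with $-\nu_j<l<0$. The evaluation at infinity is \eqref{y0}.
Thus $H^1(E)$ has no invariant part, and $y(0)$ is injective on the invariant part $U$ of $H^0(E)$.
Since $-\nu_j<n$, the space $U$ is also the fixed locus of $\aA^n\times\cP$.

Use the presentation $A=H^0(E)\oplus E_D$, $B=H^1(E)\oplus E_D$, with $\beta(x,x')=(0,x')$ and $\ev(x,x')=x|_D+x'$. Apply the localization formula to \eqref{defc} on the fiber over the origin.
The moving parts contribute $\prod_j\Pi(\nu_j)$.
On the invariant parts, $\beta$ is surjective with kernel $U$.
For $0\leq\lambda\leq1$, an invariant zero of $\beta+\lambda\overline\alpha$ in the support of $\widetilde\phi\cup\phi_0$ satisfies $-\lambda|\alpha|^2\geq\epsilon\|y(0)\|$. It therefore lies in $U$ and has $y(0)=0$, so it is the origin.
We may thus take $\lambda=0$, and we get
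\begin{equation}\label{fixedpart}
z\int_{\aA^n}c(\phi\otimes\phi_0)=z^{1-n}\prod_{j=1}^N\Pi(\nu_j)\int_U\widetilde\phi|_U\cup\phi_0 .
\end{equation}
For $n=1$ this is $\eta(\phi_1,\phi_0)$. We now assume $n\geq2$, and we compute $\widetilde\phi$ over the slice $S=\{\sum_ip_i=0\}$, as Lemma \ref{local} allows.

\medskip\noindent\textit{Step 2: resolution of the graph.}
Let $X\to S$ be the restriction of the Fulton--MacPherson space of $\aA^1$ \cite{FM}.
Its boundary has normal crossings, with one component $D_v$ for each $v\subset[n]$ with $|v|\geq2$. The divisor of $p_i-p_k$ is $\sum_{v\ni i,k}D_v$.
The subdivision $\Sigma$ defines a normal toroidal modification $X_\Sigma\to X$ \cite{KKMS}.
For a fixed cone $\sigma$, the corresponding stratum is $O_\sigma$, and the arc $p(t)$, translated into $S$, converges to the class of $b$. For any cone, let $V_\sigma$ be the closure of the stratum.

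The graph $\Lambda(p)$ is a direct sum of spaces $\Lambda_j(p)$, one for each variable. For $K\subset\bB_j$, the projection of $\Lambda_j(p)$ onto $\langle u^l\mid l\geq|K|\rangle\oplus\CC^K$ has, up to sign, the Vandermonde determinant
\begin{equation*}
\chi_{j,K}=\prod_{i\in K}\prod_{k\neq i}(p_i-p_k)^{a_j(k)}\prod_{i,k\in K,\ i<k}(p_i-p_k).
\end{equation*}
Every other Pl\"ucker coordinate is some $\pm\chi_{j,K}$ times a Schur polynomial in the $p_i$.
For $i\in v\cap\bB_j$ we have $\sum_{k\in v\setminus i}a_j(k)=\nu_j(v)$. Hence the order of $\chi_{j,K}$ along $D_v$ is the coefficient of $\ell_v$ in $f_{j,K}$.

Let $\widehat X$ be the normalization of $X_\Sigma$ in the extension generated by the $|G|$-th roots of the $p_i-p_k$.
If $K$ achieves the minimum on $\sigma$, all ratios $\chi_{j,K'}/\chi_{j,K}$ are regular on $\widehat X$ above the stratum of $\sigma$.
So $\Lambda$ extends to a subbundle over $\widehat X$, and its total space maps properly onto $\cZ$.
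The push-forward of its fundamental class, divided by the degree of $\widehat X\to X_\Sigma$, is $[\cZ]$.
The Galois group acts on $\Lambda$ through $G^n$, so it does not affect the map to $\cZ$.

\medskip\noindent\textit{Step 3: moving to the fixed strata.}
If $\sigma$ is not fixed, $m_\sigma$ corresponds to a monomial in the $p_i-p_k$ with rational exponents. It has weight one and is invertible along the stratum of $\sigma$.
By the toric formula for its divisor \cite{FS}, we have in equivariant homology
\begin{equation*}
z\,[V_\sigma]=\sum_{\sigma'}m_\sigma(n_{\sigma'/\sigma})\,[V_{\sigma'}],
\end{equation*}
where $\sigma'$ runs over the cones having $\sigma$ as a facet. All maximal cones are fixed, so iteration gives
\begin{equation}\label{move}
[X_\Sigma]=\sum_{\sigma\text{ fixed}}\kappa_\sigma\,z^{-\dim\sigma}\,[V_\sigma].
\end{equation}
The homology of $X_\Sigma$ is the Galois-invariant homology of $\widehat X$. Hence \eqref{move} gives the same relation between $[\cZ]$ and the images of the bundles $\Lambda$ over finite covers of the $V_\sigma$, each divided by the degree of its cover.

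\medskip\noindent\textit{Step 4: contribution of a fixed stratum.}
If $\sigma$ is fixed, $V_\sigma$ lies over $0\in S$, and $\CC^*$ acts trivially on it, since it acts through the cocharacter $\one$.
Above $V_\sigma$, the fibers of $\Lambda_j$ are thus sums of weight spaces, and the ambient spaces of non-zero weight are the lines $\CC u^l$.
For $K$ achieving the minimum, the projection of Step 2 is an equivariant isomorphism above $O_\sigma$. Therefore
\begin{equation*}
\Lambda_j=\Lambda_j^0\oplus\langle u^l\mid h_j(\sigma)\leq l<n,\ l+\nu_j\neq0\rangle,
\end{equation*}
where the invariant part $\Lambda^0$ lies in $U\times\prod_{i\geq1}V^{\gamma(i)}\subset\aA^\og$.
On $U$ we have $w=-W(y(0))$, so $\Lambda^0\subset Y_\og$. This proves the claims made in the definition of $Z_\sigma$.

The second summand is constant. The weights of the normal bundle of $U$ in $S\times\cP$ which do not occur in it have product
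\begin{equation*}
z^{n-1}\prod_j\ \prod_{0\leq l<h_j(\sigma),\ l+\nu_j\neq0}\bigl(-(l+\nu_j)z\bigr)=z^{n-1}\prod_j\frac{\Pi(\nu_j+h_j(\sigma))}{\Pi(\nu_j)} .
\end{equation*}
The contribution of $V_\sigma$ to $\int_U\widetilde\phi|_U\cup\phi_0$ is this factor times $\int_{Z_\sigma}\phi\otimes\phi_0$.
Together with \eqref{fixedpart} and \eqref{move}, this gives the proposition.
\end{proof}

\section{Computing the J-function}\label{s4}
Sect.~\ref{crit} gives a criterion for two series to differ by a change of variables which is polynomial in $z$.
We apply it to graph spaces in Sect.~\ref{mirror} and to homogeneous polynomials in Sect.~\ref{homog}.

\subsection{A polynomiality criterion}\label{crit}
Put $J_1=\mathrm{id}$, and define $J_n$ for $n\geq2$ by
\begin{equation*}
\eta\bigl(J_n(\phi_1,\dotsc,\phi_n),\phi_0\bigr)=\int_{\Mb_{0,n+1}}\frac{\cvir(\phi_1,\dotsc,\phi_n,\phi_0)}{z-\psi_0}.
\end{equation*}
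The J-function and the big I-function are
\begin{equation*}
J(\phi,z)=ze_\grj+\sum_{n\geq1}\frac{J_n(\phi,\dotsc,\phi)}{n!},\qquad I(\phi,z)=ze_\grj+\sum_{n\geq1}\frac{I_n(\phi,\dotsc,\phi)}{n!}.
\end{equation*}
The next lemma is a form of the criterion used in \cite{RR} for lying on Givental's Lagrangian cone.

\begin{lem}\label{criterion}
Let $\tau$ be a point of $\st$ and $\phi$ a further set of variables. Let $\cF\in\st[z,z^{-1}][\![\tau,\phi]\!]$ satisfy $\cF(\tau,0,z)=ze_\grj+\tau+O(\tau^2)$.
Assume that $\eta(\partial\cF(z),\partial'\cF(-z))$ has no negative powers of $z$, for all first-order partial derivatives $\partial,\partial'$ in $(\tau,\phi)$.
Then $\cF(\tau,\phi,z)=\cF(\bt,0,z)$ for a series $\bt\in\st[z][\![\tau,\phi]\!]$ without constant term.
\end{lem}

\begin{proof}
By the formal inverse function theorem, the equation has a unique solution $\bt$ with coefficients in $\st[z,z^{-1}]$ and without constant term.
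For each coordinate $\phi_b$, we can write uniquely $\partial_{\phi_b}\cF=\sum_av_b^a\,\partial_{\tau_a}\cF$.
The matrix $\eta(\partial_{\tau_a}\cF(z),\partial_{\tau_c}\cF(-z))$ has no negative powers of $z$ and has constant term $\eta$, so its inverse has no negative powers either.
Pairing with $\partial_{\tau_c}\cF(-z)$ then shows that $v_b^a\in\CC[z][\![\tau,\phi]\!]$.
By the chain rule, $\partial_{\phi_b}\bt=\sum_av_b^a\,\partial_{\tau_a}\bt$. Since $\bt(\tau,0)=\tau$, we conclude by induction on the degree in $\phi$.
\end{proof}

\subsection{Mirror theorem and formula for the virtual class}\label{mirror}
For a tree $T$, we define $I_T(\phi_1,\dotsc,\phi_n)$ from the leaves to the root. The leaf $i$ carries $\phi_i$.
A vertex with $k$ inputs applies $I_k$ to them, $\CC[z]$-linearly, and then applies $[\,\cdot\,]_+$ unless it is the root.

\begin{thm}\label{main}
For every LG orbifold $(W,G)$, the following hold for $\cvir^\PV$ and for $\cvir^\tp$.
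\begin{enumerate}
\item There is a series $\bt=\phi+O(\phi^2)\in\st[z][\![\phi]\!]$ with $I(\phi,z)=J(\bt(\phi,z),z)$.
\item For every $n\geq2$, we have $J_n=\sum_T(-1)^{|T|-1}[I_T]_-$.
\item The integral of $\cvir$ over a boundary stratum of $\Mb_{0,n+1}$ is obtained by placing at each vertex the correlator given by the coefficient of $z^{-1}$ in \textup{(2)}, and contracting with $\delta$ along the edges. These integrals determine $\cvir$.
\end{enumerate}
\end{thm}

\begin{proof}
We work in the topological version until the last step.

\medskip\noindent\textit{Step 1: a series containing both $I$ and $J$.}
Let $\PP^1[m|n]$ be the space of weighted stable maps of genus zero and degree one to $\PP^1$, with $m$ markings of weight one and $n$ markings of very small weight \cite{AG}.
It is smooth and projective. Only markings of small weight collide, and they do so transversally.
Let $\aA^1[m|n]$ be the open subset where no marking maps to $\infty$. Over it we add the marking $p_0=\infty$. Define $\cF$ by
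\begin{equation*}
\eta\bigl(\cF(\tau,\phi,z)-ze_\grj,\phi_0\bigr)=\sum_{m+n\geq1}\frac{z}{m!\,n!}\int_{\aA^1[m|n]}c(\tau^{\otimes m}\otimes\phi^{\otimes n}\otimes\phi_0).
\end{equation*}
Since $\aA^1[0|n]=\aA^n$, Proposition \ref{evaluation} gives $\cF(0,\phi,z)=I(\phi,z)$.

For $m\geq2$, the fixed locus of $\aA^1[m|0]$ is $\Mb_{0,m+1}$, and its normal bundle has Euler class $z(z-\psi_0)$.
Over this locus, the curve is the union of a stable curve with trivial action and of a line with two special points.
The class of the line is $\eta$, by Proposition \ref{evaluation} with $n=1$, which also handles $m=1$. Lemmas \ref{inverse} and \ref{split} give $\cF(\tau,0,z)=J(\tau,z)$.

\medskip\noindent\textit{Step 2: localization on the graph space.}
The fixed locus of $\PP^1[m|n]$ is a disjoint union, indexed by the ways of sharing the markings between $0$ and $\infty$.
Fix one of them, and let $X=\aA^1[m_0|n_0]\times\aA^1[m_\infty|n_\infty]$. The coordinates $u$ and $u'$ of the two lines are scaled with opposite weights.
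Consider the curves $\{suu'=1\}\subset\PP^1\times\PP^1$, for $s\in\aA^1$.
A point of $X$ places markings and rational tails on such a curve, using $u$ for the first group of markings and $u'$ for the second.
This gives an equivariant family over the open subset of $X\times\aA^1$ where the two groups do not meet, and this subset contains $X^{\CC^*}\times\aA^1$.

For $s=1$ we get a neighborhood of the chosen part of the fixed locus in $\PP^1[m|n]$. For $s=0$ we get the two families of Step 1, glued at their markings $p_0$.
The restriction of the class to $X^{\CC^*}$ does not depend on $s$. By Lemma \ref{split}, its contribution to the localization formula is the contraction by $\delta$ of the two integrals of Step 1, with weights $z$ and $-z$.

Now single out two markings, of either weight, and multiply the class by the pull-backs of the equivariant classes $[0]$ and $[\infty]$ at these markings.
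The first marking is then forced over $0$, with a factor $z$, and the second over $\infty$, with a factor $-z$.
Summing over the other markings, we find that $\eta(\partial\cF(z),\partial'\cF(-z))$ is a generating series of equivariant integrals over compact spaces.
It has no negative powers of $z$, and Lemma \ref{criterion} gives (1).

\medskip\noindent\textit{Step 3: inversion.}
The inverse $\bs$ of $\bt$ has Taylor coefficients $\bs_n$ which are polynomial in $z$, and $J(\phi,z)=I(\bs(\phi,z),z)$. For $n\geq2$ this reads
\begin{equation*}
J_n=\bs_n+R_n,\qquad R_n(\phi_1,\dotsc,\phi_n)=\sum_{\substack{[n]=v_1\sqcup\dotsb\sqcup v_k\\k\geq2}}I_k\bigl(\bs_{|v_1|}(\phi_{v_1}),\dotsc,\bs_{|v_k|}(\phi_{v_k})\bigr),
\end{equation*}
where the partitions are unordered and $\phi_v=(\phi_i)_{i\in v}$.
As $J_n$ has only negative powers of $z$, we get $\bs_n=-[R_n]_+$ and $J_n=[R_n]_-$. Unfolding this recursion gives (2).
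Conversely, (2) implies (1), with $\bs$ defined by the same recursion.
This is the usual recursion for the Birkhoff decomposition of a formal diffeomorphism, see \cite{CK}.

Statement (3) follows from Lemma \ref{split}, because the strata span the homology of $\Mb_{0,n+1}$ \cite{Ke}.

\medskip\noindent\textit{Step 4: the algebraic version.}
Statements (2) and (3) give cycle expressions for $\int\xi\cup\cvir^\tp$, where $\xi$ is a power of $\psi_0$ or the class of a stratum.
By Proposition \ref{transfer} they hold for $\cvir^\PV$, and (1) follows by Step 3.
\end{proof}

\begin{exa}
If all inputs are narrow, then $\widetilde\phi=1$. When no $\nu_j$ is an integer, \eqref{fixedpart} gives
\begin{equation*}
I_n(e_{\gamma(1)},\dotsc,e_{\gamma(n)})=z^{1-n}\prod_j\Pi(\nu_j)\ e_{\exp(2\pi\ci\nu)}.
\end{equation*}
These are the corresponding coefficients of \cite[Theorem 4.2]{Gu}, now for any $W$.

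Take $W=x_1^2x_2+x_2^3x_3+x_3^5x_4+x_4^{10}x_5+x_5^{11}$, with $q=(4,3,2,1,1)/11$, and write $e_k=e_{\grj^k}$.
We find $\bs_2(e_2,e_2)=e_3/11$, $\bs_2(e_2,e_3)=e_4/11$, and $\bs_3(e_2,e_2,e_2)=-2e_4/121$. Theorem \ref{main} then gives
\begin{gather*}
\langle e_3,e_3,e_6\rangle=\Pi(-\tfrac2{11})\,\Pi(\tfrac{15}{11})=-2,\qquad\langle e_2,e_2,e_3,e_6\rangle=\frac{-4-2+2}{11}=-\frac4{11},\\
\langle e_2,e_2,e_2,e_2,e_6\rangle=\frac{36-24-6-8}{121}=-\frac2{121}.
\end{gather*}
These are the three non-concave values found in \cite[Sect.~4.3]{Gu}.
\end{exa}

\begin{exa}\label{binary}
Let $W$ be a binary form of degree $d\geq3$, vanishing on the lines $\lambda_1,\dotsc,\lambda_d$, and let $G=\mu_d$. Take the broad state $\phi=\sum_as_a\cl(\cO_{\lambda_a})$, with $\sum_as_a=0$.
For three broad inputs, the fan is not subdivided and $h_j=1$ on fixed cones. The only cone giving a cycle of middle dimension is the ray of $\one$. It has $\kappa=1$, and its cycle is $d^{-2}Z$, where
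\begin{equation*}
Z=\{(c_1x,c_2x,c_3x)\mid x\in\CC^2,\ c_1^d+c_2^d+c_3^d=0\}.
\end{equation*}
By \cite{MPSW}, for a homogeneous polynomial of degree $d$, we have $\int_Z\cl(\cO_{Z'})=\deg Z\deg Z'-d\,(\PP Z\cdot\PP Z')$, where the intersection is taken in the projective hypersurface.

The surface $\PP Z$ misses the plane $\PP(\lambda_a\times\lambda_b\times\lambda_c)$ if the indices are distinct, and meets it transversally in $d$ points if exactly two agree.
If all three agree, they meet along a plane curve of degree $d$, with excess intersection number $d(3-d)$.
So the intersection number is $d(\delta_{ab}+\delta_{bc}+\delta_{ac})-d^2\delta_{ab}\delta_{bc}$. Since $[I_2(\phi,\phi)]_+=0$, we obtain
\begin{equation*}
\eta(\phi,\phi)=-d\sum_as_a^2,\qquad\langle\phi,\phi,\phi,e_{\grj^2}\rangle=d\sum_as_a^3 .
\end{equation*}
This correlator is not a function of $\eta(\phi,\phi)$.
\end{exa}

\subsection{Homogeneous polynomials}\label{homog}
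Let $W$ be homogeneous of degree $d$, and let $G=\mu_d$. Put $e_k=e_{\grj^k}$, with $e_k=0$ when $d$ divides $k$.
A state is a sum $t+\phi$, where $t=\sum_{i=1}^{d-1}t_ie_i$ and $\phi$ lies in the only broad sector.
We use multi-indices $k=(k_2,\dotsc,k_{d-1})$.

\begin{thm}\label{closed}
Assume that $N\geq5$ and $\hat c=N(1-2/d)>2$. Then Theorem \ref{main} remains true if $I$ and its Taylor coefficients are replaced by those of
\begin{equation*}
I^\circ(t+\phi,z)=e^{t_1/z}\biggl(\phi+z\sum_{k,m\geq0}\frac{t^k}{k!\,z^{|k|}}\,\frac{\eta(\phi,\phi)^m}{m!\,(2dz)^m}\,\Pi(\mu)\,\Pi(\mu+m)^{N-1}e_{d\mu}\biggr),
\end{equation*}
where $d\mu=1-2m+\sum_i(i-1)k_i$.
\end{thm}

\begin{proof}
The Taylor coefficients of $I^\circ$ are cycle expressions. By Steps 3 and 4 of the previous proof, it is enough to prove (1) in the topological version.
We interpolate between $I$ and $I^\circ$ and apply Lemma \ref{criterion}.

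\medskip\noindent\textit{Step 1: the interpolation.}
All the $\nu_j$ are now equal to one number $\nu$. For given inputs, let $\rho$ be the restriction of $\widetilde\phi$ to the origin of $\aA^n\times\cP$. It is a multiple of $z^{bN/2}$ if $b$ of the inputs are broad.
By \eqref{fixedpart}, we have $I_n=z^{1-n}\rho\,\Pi(\nu)^Ne_{d\nu}$ if $\nu\notin\ZZ$.
A class in $H^*_{\{\re W\geq0\}}(\CC^N)$ restricts to zero at the origin. Hence $I_n=0$ if $\nu\in\ZZ_{>0}$, where $U=0$, and $\rho=0$ if $\nu\in\ZZ_{\leq0}$, where $U=\CC^N$.

We allow a new input $e_*$, which counts as $e_{d-1}$ in $\nu$ and in $\rho$. If $m$ inputs are equal to $e_*$, we put $\mu=\nu-m$, and for $m\geq1$ we define
\begin{equation*}
I_n=z^{1-n}\rho\,\Pi(\mu)\,\Pi(\nu)^{N-1}e_{d\mu}.
\end{equation*}
With a second broad variable $\phi'$, set
\begin{equation*}
\cF=I(t+\phi+se_*,z)+e^{t_1/z}\phi',\qquad s=\frac{\eta(\phi+\phi',\phi+\phi')-\eta(\phi,\phi)}{2d}.
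\end{equation*}
Then $\cF=I(t+\phi,z)$ for $\phi'=0$, and $\cF=I^\circ(t+\phi',z)$ for $\phi=0$.
By Lemma \ref{local}, $\cF$ depends on $t_1$ only through a factor $e^{t_1/z}$.

Let $x$ and $\tilde x$ be two copies of the variables, and let $Q=\eta(\cF(x,z),\cF(\tilde x,-z))$. We must show that the mixed derivatives $\partial\tilde\partial Q$ have no negative powers of $z$ on the diagonal $x=\tilde x$.
For the moment, treat $s$ as an independent variable, and assign $\mu=0$ to the term $\phi'$.
Two terms of $\cF$ pair non-trivially only if $r=-\mu-\tilde\mu$ is an integer. We have
\begin{equation}\label{degree}
dr=b-2-\sum_i(i-1)k_i,
\end{equation}
where $k_i$ is the total degree in $t_i,\tilde t_i$, and $b$ is the total degree in the broad variables plus twice the total degree in $s,\tilde s$.
Write $Q=Q_{<0}+Q_{\geq0}$ according to the sign of $r$.

\medskip\noindent\textit{Step 2: the terms with $r<0$.}
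The broad terms of $\cF$ have $\mu\leq0$, so they do not contribute to $Q_{<0}$.
Fix $n$ inputs with $r<0$, and let them move on $\PP^1$. Over $(\PP^1)^n$, let $L$ be the spin bundle, where $e_*$ counts as $e_{d-1}$. Let $L'=L(D_*)$, where $D_*$ is the sum of the markings carrying $e_*$.
Then $\deg L\leq\deg L'=r<0$, and we can form the equivariant class
\begin{equation*}
\widetilde\phi|_{\text{zero section}}\cup c_{\mathrm{top}}(R^1\pi_*L')\cup c_{\mathrm{top}}(R^1\pi_*L)^{N-1}.
\end{equation*}
At a fixed point, the first factor is $\rho(z)\tilde\rho(-z)$, where tildes refer to the markings at $\infty$.
The weights of $H^1(L)$ are the $-\lambda z$ with $-\tilde\nu<\lambda<\nu$ and $\lambda\equiv\nu\bmod1$.
If $\nu\notin\ZZ$, their product is $\Pi(\nu)\cdot\Pi(\tilde\nu)|_{z\to-z}$, and the same holds for $L'$ with $\mu$ and $\tilde\mu$.
If $\nu\in\ZZ$, the restriction vanishes: either $\nu$ and $\tilde\nu$ are positive and the weight zero occurs, or one of $\rho,\tilde\rho$ is zero.

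Inserting $[0]$ and $[\infty]$ at two markings and localizing, we see that $\partial\tilde\partial Q_{<0}$ has no negative powers of $z$ on the diagonal. This remains true after the substitution for $s$, which does not involve $z$.

\medskip\noindent\textit{Step 3: the terms with $r\geq0$.}
For $\lambda\notin\ZZ_{>0}$, the degree of $\Pi(\lambda)$ is $\lfloor\lambda\rfloor$. Counting degrees in \eqref{fixedpart}, we find that a monomial of $Q$ not involving $t_1,\tilde t_1$ comes with the power of $z$ of exponent
\begin{equation*}
2+N\Bigl(\frac b2-r-1\Bigr)-b-|k|\ \geq\ (b-2-dr)\Bigl(\frac N2-2\Bigr)+\frac{dr}2(\hat c-2).
\end{equation*}
The inequality holds because $0\leq|k|\leq b-2-dr$ by \eqref{degree}.
By our hypotheses, for $r\geq0$ this exponent is positive unless $r=0$, $b=2$, and $k=0$, in which case it is zero. Therefore
\begin{equation*}
Q_{\geq0}=e^{(t_1-\tilde t_1)/z}\,(Q_0+zQ_1+z^2Q_2+\dotsb),
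\end{equation*}
where the $Q_i$ do not depend on $z,t_1,\tilde t_1$.

We have $I_2(\phi,\phi)=\eta(\phi,\phi)e_{d-1}/z$ and $I_1(e_*)=de_{d-1}/z$. With $\Psi=\phi+\phi'$, the substitution for $s$ gives
\begin{equation*}
Q_0=-\tfrac12\,\eta(\Psi-\tilde\Psi,\Psi-\tilde\Psi).
\end{equation*}
So $Q_0$ and its first derivatives vanish on the diagonal.
The series $Q_{\geq0}$ is invariant under exchanging $(x,z)$ with $(\tilde x,-z)$, so $Q_1$ is antisymmetric and also vanishes on the diagonal.
These are the only terms that could give negative powers of $z$ in $\partial\tilde\partial Q_{\geq0}$ on the diagonal.

Lemma \ref{criterion}, with $\tau=t+\phi$ and the further variable $\phi'$, now shows that $I^\circ$ is obtained from $I$ by a change of variables which is polynomial in $z$. We conclude by Theorem \ref{main}(1).
\end{proof}

\end{document}
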